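\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[The current controls blow-up in 2D ideal MHD]{The current density controls the blow-up of solutions of the two-dimensional ideal incompressible Magnetohydrodynamics equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a classical solution of the two-dimensional ideal incompressible magnetohydrodynamic (MHD) system cannot break down unless its current density $j$ becomes unbounded. The data are arbitrary in $H^s$, $s>2$, and no bound on the velocity or the vorticity is assumed. More precisely, the solution continues past a time $T$ whenever $\|j(t)\|_{L^\infty}$ has a nondecreasing integrable majorant on $[0,T)$. It also continues if the gradient of the magnetic field belongs to $L^1_tL^\infty_x$. If the initial magnetic field has no X-point, then $j\in L^1_tL^\infty_x$ is enough, so that the vorticity can be deleted from the criterion of Caflisch, Klapper and Steele. The proof uses the one-dimensional wave structure of the system in Lagrangian coordinates and its null form. Near an X-point we show in addition that the hyperbolicity of the field, measured at any given scale, is almost conserved when it is large compared with the current.
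\end{abstract}

\maketitle

\section{Introduction}
In a perfectly conducting fluid, magnetic field lines are carried by the flow and can be pressed together into thin sheets of intense current. This paper asks whether, in two dimensions, a solution can become singular without a singularity of the current. We consider the ideal incompressible MHD system
\begin{equation}\label{MHD}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla p=0,\\
\partial_t b+(u\cdot\nabla)b-(b\cdot\nabla)u=0,\\
\operatorname{div}u=\operatorname{div}b=0,\\
(u,b)|_{t=0}=(u_0,b_0),
\end{cases}
\end{equation}
on $\Omega=\R^2$ or $\mathbb T^2$. Here $u$ is the velocity, $b$ the magnetic field and $p$ the total pressure. The vorticity and the current density are
\[
\omega=\partial_1u^2-\partial_2u^1,\qquad j=\partial_1b^2-\partial_2b^1 .
\]
The data are divergence free, and
\begin{equation}\label{data}
(u_0,b_0-\bar b)\in H^s(\Omega),\qquad s>2,
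\end{equation}
for a constant vector $\bar b$, which may be zero. There is a unique maximal solution with $(u,b-\bar b)\in C([0,T^*);H^s)$.

Let $X_t$ be the flow of $u$. For fixed $t$, let $\Phi^t_\sigma$ be the flow of $b(t,\cdot)$:
\[
\partial_tX_t=u(t,X_t),\qquad \partial_\sigma\Phi^t_\sigma=b(t,\Phi^t_\sigma),\qquad X_0=\Phi^t_0=\mathrm{id}.
\]
Define
\begin{equation}\label{defY}
Y(t,\sigma,y)=X_t(\Phi^0_\sigma(y)),\quad H^{ia}=\frac{\partial Y^i}{\partial y^a},\quad W=\omega(t,Y),\quad V=j(t,Y).
\end{equation}
The momentum equation is then the wave equation $(\partial_t^2-\partial_\sigma^2)Y=-\nabla p(t,Y)$. Its curl is the system (see Lemma \ref{Lag})
\begin{equation}\label{wave}
(\partial_t\mp\partial_\sigma)(W\pm V)=\pm\mathcal Q,\qquad
\mathcal Q=2\sum_{i=1}^2Q_{01}(H^{i2},H^{i1}),
\end{equation}
where $Q_{01}(f,g)=\partial_tf\,\partial_\sigma g-\partial_\sigma f\,\partial_tg$ is a null form. We shall use \eqref{wave} to control the Lipschitz norm of the velocity by the magnetic field. We first review the known continuation criteria.

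\subsection{Previous results}
When $b=0$, system \eqref{MHD} is the incompressible Euler system. Beale, Kato and Majda \cite{BKM} proved that a smooth solution persists as long as $\omega\in L^1_tL^\infty_x$. In two dimensions the vorticity is transported, and solutions are global by the theorem of Wolibner \cite{Wol}. For the two-dimensional inviscid Boussinesq system, Chae and Nam \cite{CN} showed that a condition on the temperature gradient alone prevents blow-up. There the temperature gradient is itself the source term of the vorticity equation.

For the MHD system with magnetic diffusion, criteria involving only the velocity were obtained by He and Xin \cite{HX}, Chen, Miao and Zhang \cite{CMZ1}, and Lei and Zhou \cite{LZ}, among others.

For the ideal system, local well-posedness goes back to Schmidt \cite{Sch} and Secchi \cite{Sec}. Caflisch, Klapper and Steele \cite{CKS} proved that $T^*<\infty$ implies
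\begin{equation}\label{CKS}
\int_0^{T^*}\big(\|\omega(t)\|_{L^\infty}+\|j(t)\|_{L^\infty}\big)\,dt=\infty .
\end{equation}
This was refined and extended to other function spaces by Cannone, Chen and Miao \cite{CCM} and by Chen, Miao and Zhang \cite{CMZ2}; see also the recent paper of Zhang and Yan \cite{ZY}. Cobb and Fanelli \cite{CF1} found criteria involving a single field: it suffices that $\nabla^2u\in L^1_tL^\infty_x$, or that one of $\omega\pm j$ belongs to $L^1_tB^0_{\infty,1}$.

Much less is known about conditions on the magnetic field alone. Ohkitani \cite{Oh} suggested, on the basis of a Weber transform, that \eqref{CKS} leaves room for an improvement in this direction. Cobb and Fanelli discuss the question in \cite[Section 3.1]{CF1}. They record a criterion in terms of $b$, and explain that the linear estimates behind their velocity criterion have no magnetic counterpart in general. The magnetic conditions known to us involve more than one derivative of $b$. The simplest is $b\cdot\nabla j\in L^1_tL^\infty_x$, which comes from the planar vorticity equation
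\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega=b\cdot\nabla j .
\end{equation}
Particular scenarios of current sheet formation at a null point were studied by Klapper \cite{Kl} and by C\'ordoba and Marliani \cite{CM}.

\subsection{Motivation}
Since planar Euler flows are regular, one expects that any singularity of \eqref{MHD} is visible in the current. To the best of our knowledge this has not been proved, even under the assumption that $\nabla b$ stays bounded.

Equation \eqref{vort} loses a derivative of $j$. The Els\"asser variables $z^\pm=u\pm b$ avoid this loss, but they bring in singular integrals. If $\ell$ is the logarithm of the $H^s$ norm, they give
\[
\frac{d}{dt}\|\omega\pm j\|_{L^\infty}\lesssim\|\nabla b\|_{L^\infty}\|\nabla u\|_{L^\infty}
\lesssim\ell^2(1+\|j\|_{L^\infty})(1+\|\omega\|_{L^\infty}).
\]
The resulting bound on $\omega$ is exponential in $\ell^2$, whereas the energy estimate can afford little more than a factor $\log\ell$.

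Our starting point is the work of Zhang \cite{Zhang}, continued by Giardi \cite{Gi}. Zhang observed that ideal MHD in Lagrangian coordinates is a one-dimensional wave system with a null structure, and used this to construct solutions without assuming control of $\nabla u$ in $L^1_tL^\infty_x$. We apply this idea to the continuation problem. System \eqref{wave} yields two facts about the vorticity on a field line.

First, the sum of the two equations is the conservation law $\partial_tW=\partial_\sigma V$. It shows that the averages of $\omega$ along field lines are controlled by $\|j\|_{L^1_tL^\infty_x}$. Second, the null form contains no product of two time derivatives, so each of its terms has a magnetic factor. Integration along the two families of characteristics then controls the oscillation of $\omega$ along field lines.

At a given point $x$, the first fact handles the large scales of $\nabla u$, and the second handles the small scales of the derivative of $u$ in the direction of $b(x)$. In two dimensions this derivative and $\omega(x)$ determine $\nabla u(x)$. The outcome is an estimate of the form (see Lemma \ref{key})
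\[
\|\nabla u\|_{L^\infty}\lesssim\ell\,\big(1+\|j\|_{L^\infty}+\Lambda\big),
\]
up to an average over a short time interval. The quantity $\Lambda$ measures the hyperbolicity of $b$ around its X-points. It can a priori be as large as $\ell\|j\|_{L^\infty}$. Using the transport of magnetic flux, we replace this factor $\ell$ by $\log\ell$ (see Proposition \ref{Xp}), which is just enough.

\subsection{Statement of the result}
Periodic functions are regarded as functions on $\R^2$. We say that $b_0$ \emph{has an X-point} if there is a positively oriented $C^1$ Jordan curve in $\R^2$ along which $b_0$ does not vanish and has winding number $-1$. For $\delta>0$, let $Z_\delta(t)$ be the open $\delta$-neighbourhood of the zero set of $b(t,\cdot)$. A supremum over the empty set is zero.

\begin{theorem}\label{thm}
Let $(u,b)$ be the maximal solution of \eqref{MHD} with divergence free data satisfying \eqref{data}. Suppose that $T^*<\infty$. Then the following statements hold.
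\begin{enumerate}
\item[(a)] For every $\delta>0$,
\begin{equation}\label{maina}
\int_0^{T^*}\Big(\|j(t)\|_{L^\infty}+\sup_{0\le t'\le t}\|j(t')\|_{L^\infty(Z_\delta(t'))}\Big)\,dt=\infty .
\end{equation}
In particular the current density is unbounded, and for every $\varepsilon>0$,
\begin{equation}\label{rate}
\limsup_{t\uparrow T^*}\ (T^*-t)\,|\log(T^*-t)|^{1+\varepsilon}\,\|j(t)\|_{L^\infty}=\infty .
\end{equation}
\item[(b)] If $b_0$ has no X-point, then $\int_0^{T^*}\|j(t)\|_{L^\infty}\,dt=\infty$.
\item[(c)] In all cases, $\int_0^{T^*}\|\nabla b(t)\|_{L^\infty}\,dt=\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Parts (a) and (c) allow any zero set of $b_0$. Part (b) covers every field without zeros, in particular the constant initial fields of \cite{Zhang,Gi}. No uniform lower bound on $|b(t)|$ is required as $t\uparrow T^*$.
\item The integrals in (b) and (c) have the same scaling as \eqref{CKS}. For $b=0$ the theorem reduces to the global regularity of planar Euler flows.
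\end{enumerate}
\end{remark}

\begin{remark}
The dimension matters. Let $u$ be an axisymmetric solution of the three-dimensional Euler equations, and let $b=(-x^2,x^1,0)$. Then $u$ commutes with $b$, and $(b\cdot\nabla)b$ is a gradient. Hence $(u,b)$ solves the ideal MHD system with constant current. Applied to the singular solution in a cylinder constructed by Chen and Hou \cite{CH}, this gives a blow-up during which the magnetic field does not change.
\end{remark}

\begin{remark}
When X-points are present, we do not know whether the supremum in time in \eqref{maina} can be removed. It is used only in Proposition \ref{Xp}. It makes no difference if $\|j(t)\|_{L^\infty}$ is comparable to a nondecreasing function near $T^*$.
\end{remark}

\subsection{Notations}
We write $B(x,r)$ for an open disc, $\xi^\perp=(-\xi_2,\xi_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. Matrices carry the operator norm. Set
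\begin{gather*}
N(t)=1+\|\nabla z^+(t)\|_{L^\infty}+\|\nabla z^-(t)\|_{L^\infty},\qquad J(t)=1+\|j(t)\|_{L^\infty},\\
J^*(t)=1+\sup_{0\le t'\le t}\|j(t')\|_{L^\infty(Z_\delta(t'))},\qquad J_I=\frac1{|I|}\int_IJ(t)\,dt .
\end{gather*}
Since decreasing $\delta$ strengthens \eqref{maina}, we fix $\delta\in(0,1]$.

Fix a radial $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Let $\chi_\rho=\chi(\cdot/\rho)$ and $\varphi=\chi-\chi(2\,\cdot)$. The Fourier multipliers $P_0$ and $P_k$, $k\ge1$, have symbols $\chi(\xi)$ and $\varphi(2^{-k}\xi)$.

The notation $f\lesssim g$ means $f\le Cg$, and $f\approx g$ means $f\lesssim g\lesssim f$. Constants may depend on $s$, $\delta$, the data, and the integral in \eqref{ass} below. They never depend on the time, the point, the scale, or the parameter $\ell$ of Section \ref{pr}.

\subsection{Organization of the paper}
Section \ref{der} derives \eqref{wave} and a formula for the vorticity. Section \ref{pr} collects logarithmic inequalities and describes the field near its zeros. Section \ref{null} contains the estimates that come from the null structure. Theorem \ref{thm} is proved in Section \ref{PT}, and Proposition \ref{Xp} in the appendix, Section \ref{App}.

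\section{Derivation of the vorticity--current system in Lagrangian coordinates}\label{der}
Since $s>2$, the fields $u$ and $b$ are $C^1$, with bounded gradients on compact time intervals. The maps $X_t$ and $\Phi^t_\sigma$ are area preserving $C^1$ diffeomorphisms of $\R^2$.

\begin{Lemma}\label{Lag}
We have
\begin{equation}\label{frozen}
b(t,X_t(y))=\nabla X_t(y)\,b_0(y),\qquad X_t\circ\Phi^0_\sigma=\Phi^t_\sigma\circ X_t .
\end{equation}
For every $y$, the equations \eqref{wave} hold, the left sides being classical directional derivatives in $(t,\sigma)$. Moreover,
\begin{equation}\label{Qb}
|\mathcal Q(t,\sigma,y)|\lesssim\|\nabla u(t)\|_{L^\infty}\|\nabla b(t)\|_{L^\infty}.
\end{equation}
\end{Lemma}

\begin{proof}
Both sides of the first identity in \eqref{frozen} solve $\dot v=\nabla u(t,X_t(y))v$ with the same initial value. Thus $X_t$ maps integral curves of $b_0$ to integral curves of $b(t)$, which is the second identity. It follows that
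\[
\partial_tY=u(t,Y),\quad \partial_\sigma Y=b(t,Y),\quad
\partial_tH=\nabla u(t,Y)H,\quad \partial_\sigma H=\nabla b(t,Y)H .
\]
System \eqref{MHD} can be written as
\begin{equation}\label{Els}
\partial_tz^\pm+(z^\mp\cdot\nabla)z^\pm+\nabla p=0 .
\end{equation}
Taking the curl and using $\operatorname{div}z^\mp=0$, we obtain
\begin{equation}\label{curl}
(\partial_t+z^\mp\cdot\nabla)(\omega\pm j)=\sum_{i}\{z^{\pm,i},z^{\mp,i}\}=\pm2\sum_i\{b^i,u^i\}.
\end{equation}
This is a transport equation with a Lipschitz vector field, and both the solution and the source are bounded and continuous. It therefore holds along the integral curves of $z^\mp$, which are $t\mapsto Y(t,\sigma\mp t,y)$. Since $\det H=1$,
\[
\{b^i,u^i\}(t,Y)=\partial_\sigma H^{i1}\partial_tH^{i2}-\partial_\sigma H^{i2}\partial_tH^{i1}=Q_{01}(H^{i2},H^{i1}).
\]
This proves \eqref{wave} and \eqref{Qb}.
\end{proof}

The form of the source in \eqref{curl} is well known; its linearity in $b$ is used, for instance, in \cite{CF2}. The next lemma is a planar version of the modified Cauchy and Weber formulas for MHD \cite{VM,Oh}.

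\begin{Lemma}\label{Cau}
Fix $t<T^*$, and define $f$ and $g$ by
\[
f(X_t(y))=\omega(0,y),\qquad g(X_t(y))=\int_0^tj(t',X_{t'}(y))\,dt' .
\]
Then, for every $h>0$, $x\in\R^2$ and Schwartz function $\phi$,
\begin{align}
\int_0^h\omega(t,\Phi^t_\sigma x)\,d\sigma&=\int_0^hf(\Phi^t_\sigma x)\,d\sigma+g(\Phi^t_hx)-g(x),\label{C1}\\
\int_{\R^2}\phi\,\omega(t)\,dx&=\int_{\R^2}\big(f\phi-g\,b(t)\cdot\nabla\phi\big)\,dx .\label{C2}
\end{align}
\end{Lemma}

\begin{proof}
Adding the two equations in \eqref{wave} gives $\partial_tW=\partial_\sigma V$ in the sense of distributions in $(t,\sigma)$. Since $W$ and $V$ are continuous, we may integrate this identity over $[0,t]\times[0,h]$. For $y=X_t^{-1}(x)$ the result is \eqref{C1}, by \eqref{frozen}.

Multiply \eqref{C1} by $\phi(x)/h$ and integrate in $x$. As $\Phi^t_h$ preserves area, the terms containing $g$ become $h^{-1}\int g\,(\phi\circ\Phi^t_{-h}-\phi)\,dx$. Letting $h\to0$ gives \eqref{C2}.
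\end{proof}

\section{Preliminaries}\label{pr}
From now on we assume
\begin{equation}\label{ass}
T^*<\infty,\qquad \int_0^{T^*}\|j(t)\|_{L^\infty}\,dt<\infty .
\end{equation}
The functions in Lemma \ref{Cau} then satisfy
\begin{equation}\label{fg}
\|f\|_{L^\infty}+\|g\|_{L^\infty}\lesssim1 .
\end{equation}

We use three standard facts from the local theory \cite{Sch,Sec,KP}. The $L^2(\Omega)$ norm of $(u,b-\bar b)$ is conserved. The norm $E(t)=\|(u,b-\bar b)(t)\|_{H^s}$ is unbounded on $[0,T^*)$. Finally,
\begin{equation}\label{energy}
E(t)\le E(0)\exp\Big(C\int_0^tN(t')\,dt'\Big).
\end{equation}
The vector $\bar b$ contributes only skew-symmetric terms with constant coefficients, which do not affect these facts. It follows that $\int_0^{T^*}N\,dt=\infty$. For $\ell\in\{1,2,4,\dots\}$, define $T_\ell<T^*$ by
\begin{equation}\label{Tl}
\int_0^{T_\ell}N(t)\,dt=\ell .
\end{equation}
We call a closed interval $I\subset[0,T_\ell]$ an \emph{$\ell$-interval} if $\int_IN\,dt=1/\ell$.

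\begin{Lemma}\label{log}
There is an integer $1\le k_\ell\lesssim\ell$ such that, on $[0,T_\ell]$,
\begin{gather}
\|P_0\nabla z^\pm\|_{L^\infty}+\sum_{k>k_\ell}\|P_k\nabla z^\pm\|_{L^\infty}\lesssim1,\label{tail}\\
\|\nabla b\|_{L^\infty}\lesssim\ell J .\label{logb}
\end{gather}
On every $\ell$-interval $I$,
\begin{equation}\label{slow}
N(t)\approx\frac1{\ell|I|},\qquad t\in I .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{energy} and \eqref{Tl}, we can choose $k_\ell\lesssim\ell$ with $2^{-(s-2)k_\ell}E(t)\le1$ on $[0,T_\ell]$. Bernstein's inequality and the $L^2$ bound give \eqref{tail}. Since $\|P_k\nabla b\|_{L^\infty}\lesssim\|j\|_{L^\infty}$ for $k\ge1$, \eqref{logb} follows.

The pressure satisfies
\[
-\Delta p=\operatorname{tr}(\nabla z^+\nabla z^-)=\operatorname{div}\operatorname{div}\big((z^+-\bar b)\otimes(z^-+\bar b)\big).
\]
The last tensor is bounded in $L^1(\Omega)$, so $\|P_0\nabla^2p\|_{L^\infty}\lesssim1$. We also have $\|\Delta p\|_{L^\infty}\lesssim N^2$ and $\|\Delta p\|_{H^{s-1}}\lesssim NE$. Splitting the frequencies at $k_\ell$ gives $\|\nabla^2p\|_{L^\infty}\lesssim\ell N^2$. By \eqref{Els},
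\[
(\partial_t+z^\mp\cdot\nabla)\nabla z^\pm=-\nabla z^\pm\nabla z^\mp-\nabla^2p .
\]
Integrating along characteristics, forwards and backwards, we get
\[
|N(t_2)-N(t_1)|\lesssim\ell\int_{t_1}^{t_2}N^2\,dt,\qquad 0\le t_1\le t_2\le T_\ell .
\]
Hence $N$ is Lipschitz and $|(\log N)'|\lesssim\ell N$ almost everywhere. So $\log N$ varies by at most a constant on an $\ell$-interval, which proves \eqref{slow}.
\end{proof}

Next we approximate $b$ by affine fields, at a fixed time. Let $S(x,r)$ be the symmetric part of the mean of $\nabla b$ over $B(x,r)$, and let $\lambda(x,r)=|S(x,r)|$. Since $S(x,r)$ is a trace free symmetric $2\times2$ matrix,
\begin{equation}\label{conf}
|S(x,r)w|=\lambda(x,r)|w|\quad(w\in\R^2),\qquad \det S(x,r)=-\lambda(x,r)^2 .
\end{equation}

\begin{Lemma}\label{aff}
There is a constant $C_0$ such that
\begin{align}
\Big(r^{-2}\int_{B(x,r)}|\nabla b-S(x,r)|^4\,dy\Big)^{1/4}&\le C_0J,\label{a1}\\
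|b(y)-b(x)-S(x,r)(y-x)|&\le C_0Jr\quad\text{if }|y-x|\le r,\label{a2}\\
|S(x,r)-S(x',r')|&\le C_0J\log\frac{2r'}{r}\quad\text{if }B(x,r)\subset B(x',r').\label{a3}
\end{align}
Moreover, $\lambda(x,1)\lesssim J$. If $b(z)=0$ and the discs involved lie in $B(z,\delta/2)$, then \eqref{a1}--\eqref{a3} hold with $J^*$ in place of $J$.
\end{Lemma}

\begin{proof}
We have $\nabla b=\nabla\nabla^\perp\Delta^{-1}j$, and singular integrals map $L^\infty$ to $BMO$ \cite{St}. Thus $\|\nabla b\|_{BMO}\lesssim J$. The antisymmetric part of $\nabla b$ is bounded by $J$, so the John--Nirenberg inequality gives \eqref{a1}. Morrey's inequality then gives \eqref{a2}. Estimate \eqref{a3} follows from \eqref{a1} along a chain of discs with doubling radii.

By \eqref{a2} and the $L^2$ bound, the function $y\mapsto b(x)+S(x,1)(y-x)$ has norm $O(J)$ in $L^2(B(x,1))$. Its two terms are orthogonal, so $\lambda(x,1)\lesssim J$.

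For the local statement, let $b_1=\frac1{2\pi}\nabla^\perp\log|\cdot|*(j\mathbf 1_{B(z,\delta)})$. Then $\|b_1\|_{L^\infty}+\|\nabla b_1\|_{BMO}\lesssim J^*$. The field $b-b_1$ is harmonic in $B(z,\delta)$, with $L^2$ norm $O(J^*)$ there. Hence $|\nabla(b-b_1)|\lesssim J^*$ on $B(z,\delta/2)$, and the same argument applies.
\end{proof}

We call $B(x,r)$ a \emph{saddle disc} at time $t$ if $r\le1$ and $b(t)$ does not vanish on $\partial B(x,r)$ and has winding number $-1$ along it. A saddle disc contains a zero of $b(t)$. Define
\[
\Lambda(t)=\sup\{\lambda(x,r):\ B(x,r)\text{ is a saddle disc at time }t\}.
\]

\begin{Lemma}\label{sad}
For all $x$ and $0<r\le1$,
\begin{equation}\label{sad1}
\lambda(x,r)\le\frac{|b(x)|}{r}+C_0J+\Lambda .
\end{equation}
Moreover $\Lambda(t)\le\|\nabla b(t)\|_{L^\infty}$, and $\Lambda\equiv0$ if $b_0$ has no X-point.
\end{Lemma}

\begin{proof}
Suppose that $\lambda(x,r)>|b(x)|/r+C_0J$. By \eqref{conf} and \eqref{a2},
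\[
|b(y)-S(x,r)(y-x)|<|S(x,r)(y-x)|,\qquad |y-x|=r .
\]
So $b$ has the same winding number on this circle as the field $S(x,r)(y-x)$, namely $-1$. Thus $B(x,r)$ is a saddle disc, and \eqref{sad1} follows.

The bound $\Lambda\le\|\nabla b\|_{L^\infty}$ is immediate. Finally, let $\gamma$ bound a saddle disc at time $t$. By \eqref{frozen}, $b(t')$ does not vanish on $X_{t'}X_t^{-1}(\gamma)$ for $0\le t'\le t$. Its winding number along this curve is continuous in $t'$, so it equals $-1$ at $t'=0$. Hence $b_0$ has an X-point.
\end{proof}

For general data, \eqref{logb} only gives $\Lambda\lesssim\ell J$. The following improvement uses the evolution of the field.

\begin{proposition}\label{Xp}
There is $\ell_0\geq 2$ such that, for $\ell\ge\ell_0$ and $0\le t\le T_\ell$,
\[
\Lambda(t)\lesssim\big(J(t)+J^*(t)\big)\log\ell .
\]
\end{proposition}

The proof is given in Section \ref{App}.

\section{Estimates from the null structure}\label{null}
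In this section $I$ is an $\ell$-interval and $t\in I$ is fixed. We write
\[
\Phi_\sigma=\Phi^t_\sigma,\qquad N=N(t),\qquad \widetilde J=J(t)+J_I,
\]
and we measure the oscillation of the vorticity along field lines by
\[
d(\sigma)=\|\omega(t)\circ\Phi_\sigma-\omega(t)\|_{L^\infty}.
\]

\begin{Lemma}\label{osc}
For every $\sigma\ge0$,
\begin{equation}\label{osc1}
d(\sigma)\lesssim\widetilde J\,(1+\ell N\sigma).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{Qb}, \eqref{logb} and \eqref{slow}, the null form satisfies
\begin{equation}\label{Qint}
\int_I\sup_{\sigma,y}|\mathcal Q(t',\sigma,y)|\,dt'\lesssim\int_I\ell N(t')J(t')\,dt'\lesssim J_I .
\end{equation}
Fix $y$, and let $\theta$ be a real number with $t+\theta\in I$. Integrate \eqref{wave} along the two characteristics that meet at $(t+\theta,\theta)$:
\begin{align*}
(W+V)(t+\theta,\theta)&=(W+V)(t,2\theta)+\int_0^\theta\mathcal Q(t+\tau,2\theta-\tau)\,d\tau,\\
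(W-V)(t+\theta,\theta)&=(W-V)(t,0)-\int_0^\theta\mathcal Q(t+\tau,\tau)\,d\tau .
\end{align*}
When we subtract, the vorticity at the meeting point cancels. By \eqref{Qint},
\[
W(t,2\theta)-W(t,0)=2V(t+\theta,\theta)-V(t,2\theta)-V(t,0)+O(J_I).
\]
Taking the supremum over $y$ and using \eqref{frozen}, we find
\begin{equation}\label{tri}
d(2\theta)\lesssim\widetilde J+J(t+\theta).
\end{equation}

Since $\Phi_\sigma$ is a group of bijections, $d$ is even and subadditive. Let $0\le\sigma\le|I|$, and let $t+\theta$ lie in the left half of $I$. Then $t+\theta+\sigma/2\in I$, and \eqref{tri} gives
\[
d(\sigma)\le d(2\theta+\sigma)+d(2\theta)\lesssim\widetilde J+J(t+\theta+\sigma/2)+J(t+\theta).
\]
Averaging over these $\theta$ yields $d(\sigma)\lesssim\widetilde J$. For general $\sigma\geq0$, subadditivity gives $d(\sigma)\lesssim\widetilde J(1+\sigma/|I|)$. This is \eqref{osc1}, by \eqref{slow}.
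\end{proof}

We can now bound the full Lipschitz norm by magnetic quantities.

\begin{Lemma}\label{key}
For every $\ell$-interval $I$ and every $t\in I$,
\begin{equation}\label{key1}
N(t)\lesssim\ell\,\big(J(t)+J_I+\Lambda(t)\big).
\end{equation}
\end{Lemma}

\begin{proof}
All functions are taken at time $t$. Let $A=\|\nabla b\|_{L^\infty}$, and let $\Theta\ge\max\{1,10A\}$ be chosen later. The constants below do not depend on $\Theta$. Fix $x\in\R^2$ and a unit vector $e$ with $b(x)=|b(x)|e$.

In coordinates with axes $e$ and $e^\perp$, we have $\partial_2u^2=-\partial_1u^1$ and $\partial_2u^1=\partial_1u^2-\omega$. Together with \eqref{tail}, this gives
\begin{equation}\label{k0}
|\nabla u(x)|\lesssim1+|\omega(x)|+\sum_{k=1}^{k_\ell}|(e\cdot\nabla)P_ku(x)| .
\end{equation}

\textbf{Step 1: The vorticity.} Compare $\omega(x)$ with the mean of $\omega(\Phi_\sigma x)$ over $0\le\sigma\le1/\Theta$. By \eqref{C1} and \eqref{fg}, this mean is $O(\Theta)$. Lemma \ref{osc} then gives
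\begin{equation}\label{k1}
|\omega(x)|\lesssim\Theta+\widetilde J+\frac{\ell\widetilde JN}{\Theta}.
\end{equation}

\textbf{Step 2: The frequencies with $2^k|b(x)|\le\Theta$.} Let $r=2^{-k}$. By the Biot--Savart law, $P_k\nabla u$ is the convolution of $\omega$ with $r^{-2}\phi(\cdot/r)$, where $\phi$ is a fixed matrix valued Schwartz function. Hence \eqref{C2} and \eqref{fg} imply
\[
|P_k\nabla u(x)|\lesssim1+r^{-3}\int_{\R^2}\Big(1+\frac{|y-x|}{r}\Big)^{-5}|b(y)|\,dy .
\]
Applying \eqref{a2} on the disc of radius $r+|y-x|$ about $x$, and then \eqref{a3}, we get
\[
|b(y)|\lesssim|b(x)|+\big(\lambda(x,r)+J\big)\,r\Big(1+\frac{|y-x|}{r}\Big)^2 .
\]
By \eqref{sad1}, it follows that $|P_k\nabla u(x)|\lesssim2^k|b(x)|+J+\Lambda$. The first term sums geometrically, so
\begin{equation}\label{k2}
\sum_{\substack{1\le k\le k_\ell\\ 2^k|b(x)|\le\Theta}}|(e\cdot\nabla)P_ku(x)|\lesssim\Theta+\ell(J+\Lambda).
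\end{equation}

\textbf{Step 3: The frequencies with $2^k|b(x)|>\Theta$.} Let $r=2^{-k}$ and $\sigma=r/|b(x)|$. Then $\sigma b(x)=re$ and $\sigma A\le1/10$. Let $K$ be the convolution kernel with symbol
\[
\varphi(\xi)\,\frac{\xi^\perp}{|\xi|^2}\,\frac{e\cdot\xi}{\exp(\mathrm{i}\,e\cdot\xi)-1}.
\]
On the support of $\varphi$ we have $1/2\le|\xi|\le2<2\pi$. The symbol is therefore smooth, and $K$ is a Schwartz function with bounds uniform in $e$. With $K_r=r^{-2}K(\cdot/r)$, the Biot--Savart law reads
\[
(e\cdot\nabla)P_ku(x)=\int_{\R^2}K_r(x-y)\big[\omega(y+re)-\omega(y)\big]\,dy .
\]
We add and subtract $\omega(\Phi_\sigma y)$. Since $\Phi_\sigma$ preserves area,
\begin{equation}\label{split}
\begin{split}
(e\cdot\nabla)P_ku(x)={}&\int_{\R^2}K_r(x-y)\big[\omega(\Phi_\sigma y)-\omega(y)\big]\,dy\\
&+\int_{\R^2}\big[K_r(x-y+re)-K_r(x-\Phi_{-\sigma}y)\big]\,\omega(y)\,dy .
\end{split}
\end{equation}
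The first integral is $O(d(\sigma))$.

For the second, set $\zeta(\tau)=\Phi_{-\tau}y-y+\tau b(x)$ for $0\le\tau\le\sigma$. Then $\zeta(0)=0$ and
\[
|\zeta'(\tau)|=|b(\Phi_{-\tau}y)-b(x)|\le A\big(|\zeta(\tau)|+|y-x|+r\big).
\]
By Gronwall's inequality,
\[
|\zeta(\sigma)|\le2\sigma A\,(|y-x|+r)\le\tfrac15(|y-x|+r).
\]
The two arguments of $K_r$ in the second integral differ by $\zeta(\sigma)$. Every point of the segment joining them has modulus at least $\frac45|y-x|-\frac65r$. The mean value theorem gives
\[
|K_r(x-y+re)-K_r(x-\Phi_{-\sigma}y)|\lesssim\sigma A\,r^{-2}\Big(1+\frac{|y-x|}{r}\Big)^{-3}.
\]
Thus the second integral in \eqref{split} is $O(\sigma AN)$, which is $O(\sigma\ell JN)$ by \eqref{logb}. Using Lemma \ref{osc}, we conclude that
\[
|(e\cdot\nabla)P_ku(x)|\lesssim\widetilde J+\frac{\ell\widetilde JN}{2^k|b(x)|}.
\]
Summation yields
\begin{equation}\label{k3}
\sum_{\substack{1\le k\le k_\ell\\ 2^k|b(x)|>\Theta}}|(e\cdot\nabla)P_ku(x)|\lesssim\ell\widetilde J+\frac{\ell\widetilde JN}{\Theta}.
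\end{equation}

\textbf{Step 4: Choice of $\Theta$.} Insert \eqref{k1}, \eqref{k2} and \eqref{k3} into \eqref{k0}, and take the supremum over $x$. Since $N\le1+2\|\nabla u\|_{L^\infty}+2A$ and $A\lesssim\ell J$, we obtain
\[
N\le C\Big(\ell(\widetilde J+\Lambda)+\Theta+\frac{\ell\widetilde J}{\Theta}N\Big).
\]
Take $\Theta=C_1\ell\widetilde J$, where the constant $C_1\ge2C$ is large enough that $\Theta\ge\max\{1,10A\}$. The last term is absorbed into the left side, and \eqref{key1} follows.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{PT}
Suppose that $T^*<\infty$ and that the integral in one of (a), (b), (c) is finite. In each case \eqref{ass} holds, so Sections \ref{pr} and \ref{null} apply.

Let $\ell=2^n\ge\ell_0$ and $I_n=[T_{\ell/2},T_\ell]$. By \eqref{Tl}, $I_n$ is the union of $\ell^2/2$ consecutive $\ell$-intervals. Let $\Lambda_n$ be any measurable majorant of $\Lambda$ on $I_n$. We integrate \eqref{key1} over each of these $\ell$-intervals and add the results. This gives
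\[
\frac\ell2=\int_{I_n}N\,dt\lesssim\ell\int_{I_n}(J+\Lambda_n)\,dt .
\]
Hence there is $c>0$, independent of $n$, such that
\begin{equation}\label{cost}
\int_{I_n}(J+\Lambda_n)\,dt\ge c .
\end{equation}
The intervals $I_n$ lie in $[0,T^*)$ and have disjoint interiors.

\textit{Case 1: the integral in \textup{(a)} is finite.} By Proposition \ref{Xp}, we may take $\Lambda_n=Cn(J+J^*)$. Then \eqref{cost} gives
\[
\int_{I_n}(J+J^*)\,dt\gtrsim\frac1n .
\]
The harmonic series diverges, so $\int_0^{T^*}(J+J^*)\,dt=\infty$. Since $T^*<\infty$, this is a contradiction.

\textit{Case 2: $b_0$ has no X-point and the integral in \textup{(b)} is finite.} By Lemma \ref{sad}, we may take $\Lambda_n=0$. Summing \eqref{cost} over $n$ contradicts \eqref{ass}.

\textit{Case 3: the integral in \textup{(c)} is finite.} By Lemma \ref{sad}, we may take $\Lambda_n=\|\nabla b\|_{L^\infty}$. Since $J\le1+2\|\nabla b\|_{L^\infty}$, summing \eqref{cost} again gives a contradiction.

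It remains to prove \eqref{rate}. The function $(T^*-t)^{-1}|\log(T^*-t)|^{-1-\varepsilon}$ is increasing and integrable near $T^*$. If \eqref{rate} failed, then $\sup_{t'\le t}\|j(t')\|_{L^\infty}$ would be integrable on $[0,T^*)$, contrary to \eqref{maina}. Theorem \ref{thm} is proved. \qed

\section{Appendix: The proof of Proposition \ref{Xp}}\label{App}
Near a saddle point of a flux function, the area between level curves has a logarithmic singularity. Its coefficient is inversely proportional to the hyperbolicity of the saddle. This is a classical invariant of area preserving maps; see for example \cite{IKM}. We need a version at a positive scale, for a field that is only approximately linear there. We obtain it by testing the distribution of the flux against a function of mean zero.

\subsection{Reduction and rescaling}
Fix $t_1\le T_\ell$ and a saddle disc $B(x,r)$ at time $t_1$. Put $R=\ell^2$. If $r\ge\delta/(4R)$, then Lemma \ref{aff} gives
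\[
\lambda(x,r)\le\lambda(x,1)+C_0J(t_1)\log(2/r)\lesssim J(t_1)\log\ell .
\]
We may therefore assume that $2Rr\le\delta/2$.

Let $z(t)$ be the particle trajectory passing at time $t_1$ through a zero of $b(t_1)$ in $B(x,r)$. By \eqref{frozen}, $b(t,z(t))=0$ for all $t$. Denote by $S(t)$ and $\lambda(t)$ the quantities $S(z(t),r)$ and $\lambda(z(t),r)$ computed from $b(t)$. They are continuous in $t$. Set $\lambda_1=\lambda(t_1)$. The discs $B(x,r)$ and $B(z(t_1),r)$ both lie in $B(x,2r)$, so \eqref{a3} gives, at time $t_1$,
\begin{equation}\label{move}
\lambda(x,r)\le\lambda_1+CJ(t_1).
\end{equation}
We shall find a constant $\Gamma\ge1$ such that, for large $\ell$, the assumption
\begin{equation}\label{big}
\lambda_1\ge\Gamma J^*(t_1)\log\ell
\end{equation}
implies $\lambda_1\le2\|\nabla b_0\|_{L^\infty}$. By \eqref{move}, this proves the proposition. The implied constants below do not depend on $\Gamma$.

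Assume \eqref{big}, and let $\mu(t)=\lambda(t)/\lambda_1$. Let $[t_0,t_1]\subset[0,t_1]$ be the largest interval ending at $t_1$ on which
\begin{equation}\label{boot}
\tfrac12\le\mu(t)\le2 .
\end{equation}
Choose $\psi_0\in C^2(\R^2)$ with $\nabla^\perp\psi_0=b_0$ and $\psi_0(z(0))=0$, and put $\psi(t)=\psi_0\circ X_t^{-1}$. Since $X_t$ preserves area, \eqref{frozen} shows that $\nabla^\perp\psi=b$. Define
\[
\Psi(t,w)=\frac{\psi(t,z(t)+rw)}{\lambda_1r^2},\qquad
v(t,w)=\frac{u(t,z(t)+rw)-u(t,z(t))}{r}.
\]
Then $\Psi(t,0)=0$, and
\begin{equation}\label{trans}
\partial_t\Psi+v\cdot\nabla\Psi=0,\qquad \operatorname{div}v=0,\qquad |\nabla v|\le N,\qquad |v|\le N|w| .
\end{equation}
Let $\Pi(t,\cdot)$ be the quadratic form with $\nabla^\perp\Pi=\lambda_1^{-1}S(t)w$. It is harmonic, and $|\nabla\Pi|=\mu|w|$ by \eqref{conf}. After a rotation depending on $t$, we have $\Pi=\mu w_1w_2$.

\subsection{The estimates at a fixed time}
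Fix $t\in[t_0,t_1]$. For $2\le\rho\le R$, let
\[
\mathcal A_\rho=\{w:\rho/2\le|w|\le2\rho\}.
\]

\begin{Lemma}\label{geo}
For $|w|\le2R$,
\begin{equation}\label{g1}
|\nabla\Psi-\nabla\Pi|\lesssim\Gamma^{-1}(1+|w|),\qquad |\Psi-\Pi|\lesssim\Gamma^{-1}(1+|w|)^2 .
\end{equation}
If $\Gamma$ is large enough, then for $2\le\rho\le R$,
\begin{equation}\label{g2}
\inf_{\mathcal A_\rho}|\nabla\Psi|\gtrsim\rho,\qquad
\|\nabla^2\Psi\|_{L^2(\mathcal A_\rho)}\lesssim\rho,\qquad
\big|\mathcal A_\rho\cap\{|\Psi|\le1\}\big|\lesssim1 .
\end{equation}
The last bound also holds for $\Pi$.
\end{Lemma}

\begin{proof}
For $1\le\rho'\le2R$, the disc $B(z(t),\rho'r)$ lies in $B(z(t),\delta/2)$. So the local form of Lemma \ref{aff} applies, and $J^*(t)\le J^*(t_1)$. By \eqref{a3} and \eqref{big},
\begin{equation}\label{Sclose}
|S(z(t),\rho'r)-S(t)|\lesssim J^*(t_1)\log\ell\le\lambda_1/\Gamma .
\end{equation}
Combining this with \eqref{a2} for $\rho'=\max\{1,|w|\}$ gives the first bound in \eqref{g1}. The second follows by integration from $w=0$.

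The first bound in \eqref{g2} follows from \eqref{g1} and \eqref{boot}. The second follows from \eqref{a1}, \eqref{Sclose} with $\rho'=2\rho$, and \eqref{boot}.

For the third, use polar coordinates $(\varrho,\vartheta)$ in which $\Pi=\frac\mu2\varrho^2\sin2\vartheta$. The region $\varrho\le4$ has bounded area. For $4\le\varrho\le2R$ and large $\Gamma$, \eqref{g1} gives
\[
\big|\Psi-\tfrac\mu2\varrho^2\sin2\vartheta\big|+\big|\partial_\vartheta\Psi-\mu\varrho^2\cos2\vartheta\big|\le\varrho^2/20 .
\]
On the four arcs where $|\sin2\vartheta|\ge1/\sqrt2$, we get $|\Psi|\ge\varrho^2/8>1$. On each of the other four arcs, $\Psi$ is monotone in $\vartheta$, with $|\partial_\vartheta\Psi|\ge\varrho^2/4$. Hence the angles for which $|\Psi|\le1$ form a set of measure $O(\varrho^{-2})$. Integration against $\varrho\,d\varrho$ over $[\rho/2,2\rho]$ proves the claim. The same argument applies to $\Pi$.
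\end{proof}

Fix an odd function $F\in C_c^\infty((-1,1))$, not identically zero, with $F\ge0$ on $(0,1)$. Define
\[
\mathcal I(t)=\int_{\R^2}F'(\Psi(t,w))\,\chi_R(w)\,dw,\qquad
c_F=4\int_{\R^2}\frac{w_1w_2\,F(w_1w_2)}{|w|^4}\,dw .
\]
The last integrand is nonnegative, bounded, and $O(|w|^{-4})$ at infinity. Thus $0<c_F<\infty$.

\begin{Lemma}\label{eval}
Let $\Gamma$ be as in Lemma \ref{geo}. If $h\in C^1(\R^2)$ is supported in $\mathcal A_\rho$, with $2\le\rho\le R$, then
\begin{equation}\label{e1}
\Big|\int_{\R^2}F'(\Psi)\,h\,dw\Big|\lesssim\rho^{-1}\big(\|h\|_{L^\infty}+\|\nabla h\|_{L^\infty}\big).
\end{equation}
Moreover, if $\rho_0\in[2,R]$ is a power of two, then
\begin{equation}\label{e2}
\Big|\mathcal I(t)-\frac{c_F}{\mu(t)}\Big|\lesssim\frac1{\rho_0}+\frac{\rho_0^4}{\Gamma}.
\end{equation}
\end{Lemma}

\begin{proof}
Since $\nabla\Psi\ne0$ on $\mathcal A_\rho$, an integration by parts gives
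\[
\int F'(\Psi)\,h\,dw=-\int F(\Psi)\operatorname{div}\Big(h\,\frac{\nabla\Psi}{|\nabla\Psi|^2}\Big)\,dw .
\]
By the first bound in \eqref{g2}, the right side is at most a constant times
\[
\int_{\mathcal A_\rho\cap\{|\Psi|\le1\}}\big(\rho^{-1}|\nabla h|+\rho^{-2}|h|\,|\nabla^2\Psi|\big)\,dw .
\]
The Cauchy--Schwarz inequality and the other two bounds in \eqref{g2} give \eqref{e1}.

Write $\chi_R-\chi_{\rho_0}$ as the sum of the functions $\chi_\rho-\chi_{\rho/2}$ over the powers of two $\rho\in(\rho_0,R]$. Applying \eqref{e1} to each term, and then \eqref{g1} on $B(0,2\rho_0)$, we obtain
\begin{equation}\label{e3}
\Big|\mathcal I(t)-\int F'(\Pi)\,\chi_{\rho_0}\,dw\Big|\lesssim\frac1{\rho_0}+\frac{\rho_0^4}{\Gamma}.
\end{equation}
Since $\Delta\Pi=0$, $w\cdot\nabla\Pi=2\Pi$ and $|\nabla\Pi|=\mu|w|$, we have for $w\neq0$
\[
F'(\Pi)=\frac{4\,\Pi F(\Pi)}{\mu^2|w|^4}+\operatorname{div}\Big(\frac{F(\Pi)\nabla\Pi}{\mu^2|w|^2}\Big).
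\]
The vector field in the last term is $O(|w|)$ at the origin, so we may integrate it by parts against $\chi_{\rho_0}$. The resulting integrand is $O(\rho_0^{-2})$ and is supported in $\mathcal A_{\rho_0}\cap\{|\Pi|\le1\}$, which has bounded area. Removing $\chi_{\rho_0}$ from the first term also costs $O(\rho_0^{-2})$. Therefore
\[
\int F'(\Pi)\,\chi_{\rho_0}\,dw=\frac4{\mu^2}\int\frac{\Pi F(\Pi)}{|w|^4}\,dw+O(\rho_0^{-2})=\frac{c_F}{\mu}+O(\rho_0^{-2}),
\]
where we substituted $w=\mu^{-1/2}w'$. Together with \eqref{e3}, this proves \eqref{e2}.
\end{proof}

\subsection{Proof of Proposition \ref{Xp}}
By \eqref{trans},
\[
\mathcal I'(t)=\int_{\R^2}F'(\Psi)\;v\cdot\nabla\chi_R\,dw .
\]
The function $h=v\cdot\nabla\chi_R$ is supported in $\mathcal A_R$, and $|h|+|\nabla h|\lesssim N(t)$. Hence \eqref{e1} and \eqref{Tl} give
\[
|\mathcal I(t)-\mathcal I(t_1)|\lesssim\frac1R\int_0^{T_\ell}N\,dt'=\frac1\ell,\qquad t\in[t_0,t_1].
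\]
Now apply \eqref{e2} at the times $t$ and $t_1$. Since $\mu(t_1)=1$,
\[
\Big|\frac1{\mu(t)}-1\Big|\le C\Big(\frac1{\rho_0}+\frac{\rho_0^4}{\Gamma}+\frac1\ell\Big),\qquad t\in[t_0,t_1],
\]
where $C$ does not depend on $\rho_0$, $\Gamma$ or $\ell$. We choose first $\rho_0$, then $\Gamma$, and then $\ell_0\ge\rho_0$, so large that the right side is at most $1/4$ for all $\ell\ge\ell_0$.

With these choices, $4/5\le\mu\le4/3$ on $[t_0,t_1]$. This strictly improves \eqref{boot}, so $t_0=0$ by continuity. Consequently,
\[
\lambda_1\le2\lambda(0)\le2\|\nabla b_0\|_{L^\infty}.
\]
Thus, whether or not \eqref{big} holds, $\lambda_1\lesssim J^*(t_1)\log\ell$. We insert this into \eqref{move} and take the supremum over saddle discs. This proves Proposition \ref{Xp}. \qed

\begin{thebibliography}{99}

\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, \emph{Comm. Math. Phys.} 94 (1984), 61--66.

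\bibitem{CKS} R. E. Caflisch, I. Klapper and G. Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, \emph{Comm. Math. Phys.} 184 (1997), 443--455.

\bibitem{CCM} M. Cannone, Q. Chen and C. Miao, A losing estimate for the ideal MHD equations with application to blow-up criterion, \emph{SIAM J. Math. Anal.} 38 (2007), 1847--1859.

\bibitem{CN} D. Chae and H.-S. Nam, Local existence and blow-up criterion for the Boussinesq equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997), 935--946.

\bibitem{CH} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data, I and II, arXiv:2210.07191 and arXiv:2305.05660.

\bibitem{CMZ1} Q. Chen, C. Miao and Z. Zhang, The Beale--Kato--Majda criterion for the 3D magneto-hydrodynamics equations, \emph{Comm. Math. Phys.} 275 (2007), 861--872.

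\bibitem{CMZ2} Q. Chen, C. Miao and Z. Zhang, On the well-posedness of the ideal MHD equations in the Triebel--Lizorkin spaces, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 561--578.

\bibitem{CF1} D. Cobb and F. Fanelli, Symmetry breaking in ideal magnetohydrodynamics: the role of the velocity, arXiv:2102.13586.

\bibitem{CF2} D. Cobb and F. Fanelli, Els\"asser formulation of the ideal MHD and improved lifespan in two space dimensions, arXiv:2009.11230.

\bibitem{CM} D. C\'ordoba and C. Marliani, Evolution of current sheets and regularity of ideal incompressible magnetic fluids in 2D, \emph{Comm. Pure Appl. Math.} 53 (2000), 512--524.

\bibitem{Gi} M. Giardi, Ideal MHD below the classical well-posedness threshold, arXiv:2609.01093.

\bibitem{HX} C. He and Z. Xin, On the regularity of weak solutions to the magnetohydrodynamic equations, \emph{J. Differential Equations} 213 (2005), 235--254.

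\bibitem{IKM} A. Izosimov, B. Khesin and M. Mousavi, Coadjoint orbits of symplectic diffeomorphisms of surfaces and ideal hydrodynamics, \emph{Ann. Inst. Fourier} 66 (2016), 2385--2433.

\bibitem{KP} T. Kato and G. Ponce, Commutator estimates and the Euler and Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 41 (1988), 891--907.

\bibitem{Kl} I. Klapper, Constraints on finite-time current sheet formation at null points in two-dimensional ideal incompressible magnetohydrodynamics, \emph{Phys. Plasmas} 5 (1998), 910--914.

\bibitem{LZ} Z. Lei and Y. Zhou, BKM's criterion and global weak solutions for magnetohydrodynamics with zero viscosity, \emph{Discrete Contin. Dyn. Syst.} 25 (2009), 575--583.

\bibitem{Oh} K. Ohkitani, A note on regularity conditions on ideal magnetohydrodynamic equations, \emph{Phys. Plasmas} 13 (2006), 044504.

\bibitem{Sch} P. G. Schmidt, On a magnetohydrodynamic problem of Euler type, \emph{J. Differential Equations} 74 (1988), 318--335.

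\bibitem{Sec} P. Secchi, On the equations of ideal incompressible magneto-hydrodynamics, \emph{Rend. Sem. Mat. Univ. Padova} 90 (1993), 103--119.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{VM} V. A. Vladimirov and H. K. Moffatt, On general transformations and variational principles for the magnetohydrodynamics of ideal fluids. Part 1, \emph{J. Fluid Mech.} 283 (1995), 125--139.

\bibitem{Wol} W. Wolibner, Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long, \emph{Math. Z.} 37 (1933), 698--726.

\bibitem{Zhang} H. Zhang, Low regularity solutions for the Cauchy problem of the ideal incompressible Magnetohydrodynamics equations, arXiv:2407.20531.

\bibitem{ZY} Q. Zhang and K. Yan, Transport equation theory in the Triebel--Lizorkin spaces and its applications to the ideal fluid flows, arXiv:2601.10071.

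\end{thebibliography}
\end{document}
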